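\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=2cm,vmargin=3cm]{geometry}
\setlist[enumerate]{leftmargin=*}
\setlist[itemize]{labelindent=\parindent,leftmargin=*}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\Ind{\operatorname{Ind}}
\newcommand\supp{\operatorname{supp}}
\newcommand\tr{\operatorname{tr}}
\newcommand\vol{\operatorname{vol}}
\newcommand\disc{\operatorname{disc}}
\newcommand\GL{\mathrm{GL}}
\newcommand\Mp{\mathrm{Mp}}
\newcommand\OO{\mathrm{O}}
\newcommand\SO{\mathrm{SO}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\ST{\mathrm{S}\Theta}
\newcommand\1{\mathbf{1}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\I{\mathbb{I}}
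\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\cB{\mathcal{B}}
\newcommand\cD{\mathcal{D}}
\newcommand\cH{\mathcal{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cT{\mathcal{T}}
\newcommand\cV{\mathcal{V}}

\title{The Shimura--Waldspurger correspondence for $\Mp_{2n}$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the generic part of the automorphic discrete spectrum of the metaplectic group $\Mp_{2n}$ over every global function field of odd characteristic, with no restriction on the rank or on the ramification.
The answer is the multiplicity formula which Gan and Ichino obtained over number fields.
Since Arthur's classification is not available over function fields, we compare $\Mp_{2n}$ directly with twisted $\GL_{2n}$ by means of a trace formula which has only regular elliptic terms.
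\end{abstract}

\maketitle

\section{\textbf{Introduction}}

The correspondence found by Shimura \cite{shimura} between modular forms of half integral and of integral weight was recast by Waldspurger \cite{w1,w2} as a description of the discrete spectrum of $\Mp_2$, in which a root number decides which representations are automorphic.
Gan and Ichino \cite{gi} extended this description to the generic part of the discrete spectrum of $\Mp_{2n}$.
Their hypothesis on nonsplit orthogonal groups was later verified by Ishimoto \cite{ishimoto}, and W.-W.~Li \cite{li4} went on to treat all $A$-parameters by stabilizing the trace formula.

These results concern number fields.
Over a function field, V.~Lafforgue \cite[\S 14]{vlaff} and Zhao \cite{zhao} have attached Galois parameters to genuine cusp forms, but their method does not say which representations occur for a given parameter, nor how often.
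Our purpose is to prove the multiplicity formula of Gan and Ichino over every function field of odd characteristic, so that it now holds over all global fields of characteristic different from $2$.

We cannot follow the proofs over number fields.
They start from Arthur's endoscopic classification \cite{a}, and neither this classification nor the stable trace formula is at our disposal in positive characteristic.
A simple trace formula of the usual kind would not be enough either, because it sees only representations with prescribed square-integrable components.
There is a local difficulty as well: in small characteristic, we cannot appeal to the local integrability of characters.

\subsection{Near equivalence classes}

Let $F$ be a global function field of odd characteristic and $\A$ its ad\`ele ring.
Fix a nontrivial character $\psi$ of $F \backslash \A$.
We write $L^2_{\disc}(\Mp_{2n})$ for the genuine discrete part of $L^2(\Sp_{2n}(F) \backslash \Mp_{2n}(\A))$.

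Fix a prime $\ell$ invertible in $F$ and an isomorphism $\overline{\mathbb{Q}}_\ell \cong \C$.
By L.~Lafforgue \cite{llaff}, isobaric automorphic representations of $\GL_N(\A)$ correspond to $N$-dimensional semisimple $\ell$-adic representations of the Weil group of $F$.
A \emph{generic elliptic $A$-parameter} for $\Mp_{2n}$ is a sum
\[
 \phi = \phi_1 \oplus \dots \oplus \phi_r
\]
of pairwise distinct cuspidal automorphic representations $\phi_j$ of $\GL_{N_j}(\A)$, with $\sum_j N_j = 2n$, whose $\ell$-adic representations are symplectic.
By \cite{llaff}, each localization $\phi_v$ is a tempered symplectic representation of the Weil--Deligne group $L_{F_v}$.
Let $L^2_{\phi,\psi}(\Mp_{2n})$ be the sum of the irreducible summands $\pi$ of $L^2_{\disc}(\Mp_{2n})$ such that, for almost all $v$, the Satake parameter of $\pi_v$ relative to $\psi_v$ is that of $\phi_v$.

\subsection{Local $L$-packets}

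Suppose for the moment that $F$ is a local field of odd positive characteristic, and let $\phi$ be a $2n$-dimensional tempered symplectic representation of $L_F$.
Let $S_\phi$ be the component group of its centralizer in $\Sp_{2n}(\C)$.
A decomposition $\phi = \phi' \oplus \phi''$ into symplectic representations of dimensions $2n'$ and $2n''$ gives an element $(1,-1)$ of the centralizer.
For $\eta \in \hat{S}_\phi$, we write $\eta(\phi'')$ for the value of $\eta$ at this element, and we put $\epsilon(\phi'') = \epsilon(\frac12, \phi'', \psi)$.

We call a test function \emph{regular} if its support consists of regular semisimple elements.
A regular function $f$ on $\Mp_{2n}$ has an endoscopic transfer $f^{n',n''}$, which is a function of two characteristic polynomials (\S\ref{ss:factors}).
The twisted character of the representation of $\GL_{2n}(F)$ with parameter $\phi$ gives a distribution $\ST_\phi$ on the space of characteristic polynomials (\S\ref{ss:relations}).

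\begin{thm}
\label{t:local}
There is a unique family $\{ \pi_\eta \mid \eta \in \hat{S}_\phi \}$ of pairwise inequivalent irreducible genuine tempered representations of $\Mp_{2n}(F)$ such that
\begin{equation}
\label{eq:ecr}
 \sum_{\eta \in \hat{S}_\phi} \eta(\phi'') \tr \pi_\eta(f) = \epsilon(\phi'') \, (\ST_{\phi'} \otimes \ST_{\phi''})(f^{n',n''})
\end{equation}
for all decompositions $\phi = \phi' \oplus \phi''$ as above and all regular $f$.
\end{thm}

These packets come from those of Gan and Savin \cite{gs} through close local fields, in the way that Ganapathy and Varma \cite{gv} obtained packets for split classical groups in large characteristic.

\subsection{Multiplicity formula for $\Mp_{2n}$}

Let $F$ be global again and let $\phi = \bigoplus_j \phi_j$ be a generic elliptic $A$-parameter.
Each $\eta = \bigotimes_v \eta_v$ in $\hat{S}_{\phi,\A} = \bigoplus_v \hat{S}_{\phi_v}$ defines an irreducible genuine representation $\pi_\eta = \bigotimes_v \pi_{\eta_v}$ of $\Mp_{2n}(\A)$.
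Our main result is:

\begin{thm}
\label{t:main}
Let $F$ be a global function field of odd characteristic and $\phi$ a generic elliptic $A$-parameter for $\Mp_{2n}$.
Then $L^2_{\phi,\psi}(\Mp_{2n})$ is cuspidal and
\[
 L^2_{\phi,\psi}(\Mp_{2n}) \cong \bigoplus_{\eta \in \hat{S}_{\phi,\A}} m_\eta \pi_\eta,
 \qquad
 m_\eta =
 \begin{cases}
  1 & \text{if $\prod_v \eta_v(\phi_{j,v}) = \epsilon(\frac12, \phi_j)$ for all $j$;} \\
  0 & \text{otherwise.}
 \end{cases}
\]
\end{thm}

The condition on $\eta$ is the condition $\Delta^* \eta = \epsilon_\phi$ of \cite[Theorem 1.4]{gi}.
The following is immediate.

\begin{cor}
The generic part of $L^2_{\disc}(\Mp_{2n})$ is multiplicity-free.
If $\phi$ is cuspidal, then $L^2_{\phi,\psi}(\Mp_{2n}) \ne 0$ if and only if $\epsilon(\frac12,\phi) = 1$ or some $\phi_v$ contains an irreducible symplectic representation with odd multiplicity.
\end{cor}

\begin{rem}
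We use Arthur's work and its consequences only over $p$-adic fields, in the form recalled in \S\ref{ss:char0}.
Through it, our results depend on the twisted weighted fundamental lemma in characteristic zero, exactly as \cite{gi} and \cite{li4} do (see \cite{agikms}).
Nothing is assumed in positive characteristic.
We do not obtain a multiplicity formula for nongeneric parameters, which our method does not separate from the continuous spectrum.
\end{rem}

\subsection{Idea of the proof}

At one auxiliary place $u$, we take a test function supported on split elements whose eigenvalues have very large and very different valuations.
This idea goes back to Flicker's regular trace formula \cite{flicker}.
Only regular elliptic terms survive, and yet nothing is required of an automorphic representation except that it be unramified at $u$.

We stabilize these terms for $\Mp_{2n}$, twisted $\GL_{2n}$ and even orthogonal groups at the same time.
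The three formulas involve only two kinds of stable sums, $\cB$ and $\cD$.
We localize them at a system of Hecke eigenvalues, removing the continuous spectrum by multipliers in the spirit of \cite{lv,blzz}.
V.~Lafforgue's theorem for orthogonal groups shows that $\cD$ does not contribute to $\phi$.
Thus twisted $\GL_{2n}$ computes $\cB$, which in turn computes the spectrum of $\Mp_{2n}$.
When $r>1$, this requires the twisted trace of an Eisenstein series (Appendix \ref{a:eis}).

The resulting identity holds only for regular test functions, and two more points are needed to deduce Theorem \ref{t:main}.
\begin{itemize}
\item Irreducible characters are linearly independent on the regular set.
We bring this over from characteristic zero by an estimate for elliptic orbital integrals which is uniform in a family of close fields (Lemma \ref{l:tight}).
This estimate is what allows every odd characteristic.
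\item Only finitely many representations occur in the identity.
Here we use the functional equation of Plancherel measures, as Gan and Lomel\'{\i} \cite{gl} did for another purpose.
\end{itemize}

\subsection*{Notation}

All local fields are nonarchimedean of odd residual characteristic, with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$.
Representations of $\Mp_{2n}$ are genuine and test functions on it are anti-genuine.
We regard $\Sp_{2n}(\cO)$ as a subgroup of $\Mp_{2n}$ by the standard splitting.
We let $\chi_\psi$ be the genuine character of the cover of $\GL_k$ which appears in the Schr\"odinger model of the Weil representation $\omega_\psi$.
We use it to identify genuine representations of Levi subgroups with those of groups $\prod_j \GL_{k_j} \times \Mp_{2n_0}$, and to define Satake parameters.
A symplectic parameter is \emph{discrete} if it is a multiplicity-free sum of irreducible symplectic representations.

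\section{\textbf{Transfer of orbital integrals}}

\subsection{Regular classes}

Let $F$ be a local or global field of characteristic different from $2$.
Let $\cP_n(F)$ be the set of separable monic polynomials $P$ of degree $2n$ with $x^{2n} P(1/x) = P(x)$.
The algebra $E_P = F[x]/(P)$ has an involution with $\bar{x} = x^{-1}$.
Let $E_P^\natural$ be its fixed subalgebra and $T_P$ the torus of elements of norm one.
We call $P$ \emph{elliptic} if $T_P$ is anisotropic, that is, if all irreducible factors of $P$ are self-reciprocal.

We consider three types of spaces $X$ with a conjugation action of a group $G$.
\begin{itemize}
\item Type A: $G = \GL_{2n}$ and $X = \GL_{2n}\theta$, where $\theta$ is the pinned outer involution, with fixed group $\Sp_{2n}$.
\item Type C: $X = G = \Sp_{2n}$. Test functions live on $\Mp_{2n}$.
\item Type D: $X$ is the disjoint union of the groups $\SO(V)$, where $V$ runs over the quadratic spaces of dimension $2n$ up to isometry, and $G = \OO(V)$ acts on $\SO(V)$.
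\end{itemize}
For $\gamma \in X(F)$, put $y = \gamma^2$ in type A and $y = \gamma$ otherwise, and let $P_\gamma$ be the characteristic polynomial of $y$.
We say that $\gamma$ is \emph{regular} if $P_\gamma \in \cP_n(F)$, and \emph{elliptic} if moreover $P_\gamma$ is elliptic.

The element $y$ preserves a nondegenerate bilinear form $\beta$.
This is the given form in types C and D, and it is $\langle g^{-1}v, w \rangle$ for $\gamma = g\theta$ in type A, where $\langle \cdot, \cdot \rangle$ is the symplectic form.
If $P_\gamma = P \in \cP_n(F)$, we may identify the underlying space with $E_P$ so that $y = x$ and $\beta(v,w) = \tr(c v \bar{w})$.
Here $c \in E_P^\times$ satisfies $\bar{c} = -xc$, $\bar{c} = -c$ or $\bar{c} = c$ according to the type, and every such $c$ occurs.
Hence in all three types the centralizer of $\gamma$ is $T_P$, and the classes with polynomial $P$ form a torsor under
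\[
 H^1(F, T_P) = (E_P^\natural)^\times / \mathrm{N}(E_P^\times).
\]

\subsection{Transfer factors}
\label{ss:factors}

Let $F$ be local.
Then $H^1(F,T_P)$ is a product of copies of $\{\pm 1\}$, one for each self-reciprocal irreducible factor of $P$.
A \emph{factorization} of a regular $\gamma$ is a pair $(P',P'') \in \cP_{n'}(F) \times \cP_{n''}(F)$ such that $P_\gamma(x) = P'(x)P''(x)$ in types A and D, and $P_\gamma(x) = P'(x)P''(-x)$ in type C.
Let $\kappa$ be the product of the signs attached to the second factor.

We use the following transfer factors $\Delta(\gamma; P', P'')$, whose definitions make sense in any odd characteristic.
In types A and D, we take Waldspurger's formulas \cite[\S 1.10]{w3}, which read $\Delta = \kappa(c R)$.
Here $R$ is an explicit monomial in $-1$, $2$, $x$, $1 \pm x$, $\frac{dP}{dx}(x)$ and $P(\pm 1)$, with $P = P_\gamma$.
In type D we use the same formula for all $V$, taking the constant in \cite{w3} which depends on a pinning to be $1$.
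In type C, we take W.-W.~Li's factor \cite{li1}
\[
 \Delta(\gamma; P', P'') = \frac{\Theta^+ - \Theta^-}{|\Theta^+ - \Theta^-|}(\gamma') \cdot \frac{\Theta^+ + \Theta^-}{|\Theta^+ + \Theta^-|}(\gamma'') \cdot \kappa(R).
\]
Here $\gamma \in \Mp_{2n}$ is the image of $(\gamma', \gamma'') \in \Mp_{2n'} \times \Mp_{2n''}$, the $\Theta^\pm$ are the characters of the two halves of $\omega_\psi$, and $R$ is an explicit rational expression in $x$, $P'$, $P''$.
If $\delta$ is regular, then some Lagrangian is transversal to its image under $\delta$.
In the associated Schr\"odinger model, $\omega_\psi(\delta)$ has a kernel $a\,\psi(Q(z,z'))$ with $Q$ a quadratic form, and the phase of $(\Theta^+ \pm \Theta^-)(\delta)$ is $a/|a|$ times the Weil index of $Q(z, \pm z)$; see \cite{thomas}.

We need three properties of these factors.
\begin{enumerate}[label=($\Delta$\arabic*)]
\item For fixed $(P',P'')$, the ratio $\Delta(\gamma; P',P'')/\Delta(\gamma; P_\gamma, 1)$ transforms under $H^1(F,T_{P_\gamma})$ by $\kappa$.
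\item If $\gamma$ and $(P',P'')$ are rational over a global field, then almost all local factors are $1$ and their product is $1$.
\item If $\gamma$ is diagonal, then $\Delta = 1$ in types A and D, and $\Delta = \chi_\psi(\gamma)$ in type C.
\end{enumerate}
Property ($\Delta$2) follows from Hilbert reciprocity, from Weil's product formula, and from the fact that $\prod_v a_v/|a_v| = 1$ for rational $\delta$ \cite{weil}.
Property ($\Delta$3) is read off from the Schr\"odinger model, in which the diagonal torus acts by $\chi_\psi$ times a dilation.
Property ($\Delta$1) is clear in types A and D.
In type C it is the cocycle property of \cite{li1} if $\operatorname{char} F = 0$, and the general case is part of Corollary \ref{c:fl}.

Give the maximal compact subgroup of $T_P(F)$ volume one.
For a test function $f$, put
\[
 f^{n',n''}(P',P'') = \sum_\gamma \Delta(\gamma; P',P'') \, |D(\gamma)|^{\frac12} \int_{T_{P_\gamma}(F) \backslash G(F)} f(g^{-1} \gamma g) \, dg,
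\]
where $D$ is the Weyl discriminant and $\gamma$ runs over the regular classes with factorization $(P',P'')$.
The map $\gamma \mapsto P_\gamma$ is smooth on the regular set.
Hence $f^{n',n''} \in C_c^\infty(\cP_{n'}(F) \times \cP_{n''}(F))$ if $f$ is regular, and every element of $C_c^\infty(\cP_n(F))$ is of the form $f^{n,0}$ with $f$ regular.

\subsection{Some results in characteristic zero}
\label{ss:char0}

In this subsection $\operatorname{char} F = 0$.
Then $f^{n',n''}$ is the endoscopic transfer of $f$ to $\SO_{2n'+1} \times \SO_{2n''}$, $\SO_{2n'+1} \times \SO_{2n''+1}$ or $\SO_{2n'} \times \SO_{2n''}$ in types A, C or D, respectively, where all quasi-split forms of the even factors are taken together.
It is a stable orbital integral on that group \cite{ngo,w4,li1}.
We will use the following results, in which $\phi$ is tempered symplectic unless otherwise stated.

\begin{enumerate}[label=(\alph*)]
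\item (Arthur \cite[Chapter 2]{a}.)
Let $\tau_\phi$ be the representation of $\GL_{2n}(F)$ with parameter $\phi$, on which $\theta$ acts so as to fix a Whittaker functional.
Let $\ST_\phi$ be the sum of the characters of the (at most $2^n$) members of the $L$-packet of $\phi$ for split $\SO_{2n+1}$.
Then $\tr \tau_\phi(f) = \ST_\phi(f^{n,0})$ for $f$ of type A.
The $\ST_\phi$ separate stable orbital integrals, and a stable orbital integral which is killed by all nondiscrete $\ST_\phi$ vanishes at nonelliptic $P$.
If $\phi$ is discrete, then some $f$ of type A has trace $1$ on $\tau_\phi$ and trace $0$ for all other tempered symplectic parameters.

\item (Gan--Savin \cite{gs}, Luo \cite{luo2}; see also \cite{gi,li4}.)
The irreducible representations of $\Mp_{2n}(F)$ are indexed by pairs $(\phi,\eta)$, with $\phi$ an arbitrary symplectic parameter and $\eta \in \hat{S}_\phi$.
For tempered $\phi$, they are tempered and \eqref{eq:ecr} holds for all $f$.
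They are square-integrable if and only if $\phi$ is discrete.
If $\phi = \varphi \oplus \varphi^\vee \oplus \phi_0$, they are subquotients of representations induced from $\tau_\varphi \otimes \pi_0$, with $\pi_0$ in the packet of $\phi_0$.
If $\psi$ has order zero, then the packet of a tempered $\phi$ has an unramified member if and only if $\phi$ is unramified, and in this case it consists of one irreducible principal series.

\item (\cite{gs}, \cite[Appendix B]{ag}.)
Let $\pi$ be any irreducible representation of $\Mp_{2n}(F)$, with parameter $\phi$.
Let $\mu(s,\pi)^{-1}$ be the composite of the two standard intertwining operators on the representation $\Ind(|\cdot|^s \otimes \pi)$ of $\Mp_{2n+2}(F)$, for the measures determined by $\psi$.
Then, up to sign,
\[
 \mu(s,\pi) = \gamma(s,\phi,\psi) \, \gamma(-s,\phi,\bar\psi) \, \gamma(2s,\1,\psi) \, \gamma(-2s,\1,\bar\psi).
\]

\item (Kazhdan \cite{k1}, Arthur \cite{a93}; see \cite{li2,luo1,luo2} for covers.)
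Call a test function on $\Mp_{2n}(F)$ \emph{cuspidal} if it has trace zero on all properly induced representations.
Its nonelliptic regular orbital integrals then vanish.
A virtual character which kills all cuspidal functions is a linear combination of properly induced characters.
Let $\|\Theta\|$ be the $L^2$-norm of $|D|^{1/2}\Theta$ on the set of elliptic classes, for the measure in the Weyl integration formula.
For irreducible tempered characters of $\Mp_{2n}$ or $\SO_{2n+1}$, the orthogonality relations bound $\|\Theta\|^2$ by the order of an $R$-group, hence in terms of $n$.
\end{enumerate}

Let $\cH_n$ be the algebra of invariant regular functions on $\GL_{2n}(\C)$.
For $h \in \cH_n$, we write $h(t' \oplus t'') = \sum h'(t') h''(t'')$ with $h' \in \cH_{n'}$ and $h'' \in \cH_{n''}$.
Assume that $\psi$ has order zero, and give $G(\cO)$ volume one.
By the Satake isomorphism and the standard representation of the $L$-group, $h$ defines spherical functions $h_A$, $h_C$, $h_D$ of the three types.
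Here $h_D$ is zero on $\SO(V)$ unless $V$ has a self-dual lattice.
Put $b(h) = h_A^{n,0}$ and $d(h) = h_D^{n,0}$.
The fundamental lemma takes the following form.

\begin{prop}
\label{p:fl}
On factorizations of regular elements, we have
\[
 h_A^{n',n''} = \sum b(h') \otimes d(h''), \qquad
 h_C^{n',n''} = \sum b(h') \otimes b(h''), \qquad
 h_D^{n',n''} = \sum d(h') \otimes d(h'').
\]
\end{prop}

\begin{proof}
Consider types A and D.
Scaling $\beta$ by $z \in \cO^\times$ preserves the spherical function and multiplies $\Delta$ by $\kappa(z)$.
Since $\kappa|_{F^\times}$ is the discriminant character of $P''$, both sides vanish if this character is ramified.
In type D, both sides also vanish if the discriminant of $P'P''$ is ramified.
In the remaining cases the endoscopic datum is unramified, and changing the pinning constant by a unit does not affect $\Delta$.
The assertion is then the fundamental lemma for the spherical Hecke algebra, which holds in every residual characteristic by \cite{ngo,w4,hales,lmw,lw}.

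In type C, apply $\ST_{\phi'} \otimes \ST_{\phi''}$ to both sides.
By (a) and (b), both give $h(\phi' \oplus \phi'')$ if $\phi' \oplus \phi''$ is unramified and $0$ otherwise.
Hence they are equal (compare \cite{luo1}).
\end{proof}

\section{\textbf{Close local fields}}

In this section and the next, $F = \mathbb{F}_q((\varpi))$ has odd characteristic $p$.
We use the method of Deligne \cite{deligne} and Kazhdan \cite{k2}, and we arrange the fields in one family as in \cite{lihuerta}.

\subsection{A family of fields}

Let $\I = \{ 1, 2, \dots, \infty \}$, with the topology of the one-point compactification.
Put $F_\infty = F$, and let $F_i$ be obtained from $W(\mathbb{F}_q)[1/p]$ by adjoining an $i$-th root of $p$.
Teichm\"uller expansions identify each $F_i$ with $F$ as a measure space.
The field operations are continuous on $\I \times F$, because the rings of integers of $F_i$ and $F$ agree modulo the $i$-th powers of their maximal ideals.
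Choose characters $\psi_i$ with $\psi_\infty = \psi$ such that $(i,x) \mapsto \psi_i(x)$ is locally constant.

For a smooth scheme $Y$ over $\Z[\frac12]$, the union of the $Y(F_i)$ is then a locally compact totally disconnected space over $\I$, which we call the \emph{family} of $Y$.
The formulas of the Schr\"odinger model make the groups $\Mp_{2n}(F_i)$ a two-fold cover of the family of $\Sp_{2n}$.
A test function $f$ over $F$ extends to a locally constant compactly supported function $(f_i)$ on the family, and any two extensions agree for large $i$.
By Hensel's lemma, a smooth morphism gives a map of families which is locally a projection with fiber $\cO^d$.
Hence integration along its fibers preserves locally constant compactly supported functions.

\begin{lem}
\label{l:const}
The function $(i, P', P'') \mapsto f_i^{n',n''}(P',P'')$ is locally constant on the set of factorizations of regular elements.
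Ellipticity is a locally constant condition on the family of $\cP_n$.
\end{lem}

\begin{proof}
A decomposition of a separable polynomial into factors persists nearby by Hensel's lemma, and passes to limits by compactness.
So the irreducible factors of $P$ vary continuously.
For the same two reasons, it is a locally constant condition that an element be a norm from a field factor of $E_P$ which is stable under the involution.
It follows that $\kappa$ is locally constant and that the conjugacy classes above $P$ vary in open and closed pieces.
Weil indices are finite Gauss sums, so $\Delta$ is locally constant.
The maximal compact subgroups of the $T_P$ are defined by the integrality of a characteristic polynomial.
They form an open and closed set which is proper over the family of $\cP_n$, so their volumes for an invariant differential form are locally constant.
It remains to integrate along the fibers of $\gamma \mapsto P_\gamma$.
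\end{proof}

Spherical functions with a given Satake transform form a locally constant function on the family.
Letting $i \to \infty$, we obtain:

\begin{cor}
\label{c:fl}
Property \textup{($\Delta$1)} and Proposition \ref{p:fl} hold over $F$.
\end{cor}

\subsection{Hecke algebras}
\label{ss:kazhdan}

Let $G$ be a product of general linear groups and at most one metaplectic group.
For $m \ge 1$, let $K_m$ be its $m$-th principal congruence subgroup and $H_m$ the algebra of $K_m$-biinvariant test functions.
A representation is \emph{of level $m$} if it is generated by its $K_m$-fixed vectors.
Recall from \cite{bd}, which includes finite central extensions, that these representations form a finite union of Bernstein components, compatibly with parabolic induction, and that $H_m$ is finitely presented.

In particular, the component of level $m$ of any test function lies in the two-sided ideal generated by the unit of $H_m$, and is therefore congruent to an element of $H_m$ modulo commutators.
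The same holds for twisted commutators in type A.
So we may replace a test function by an element of $H_m$ without changing its traces on irreducible representations of level $m$, the other traces becoming zero.

\begin{lem}
\label{l:kaz}
For large $i$, there is an isomorphism $H_m(F) \cong H_m(F_i)$ which matches double cosets and sends any given $f$ to $f_i$ once $i$ is large enough.
The resulting bijection $\pi \mapsto \pi_i$ on representations of level $m$ preserves square-integrability and temperedness, and commutes with parabolic induction.
If $\pi$ is an irreducible representation of $\Mp_{2n}(F)$, then $\mu(s,\pi_i) = \mu(s,\pi)$ for large $i$.
\end{lem}

\begin{proof}
For linear groups, the isomorphism is Kazhdan's \cite{k2}; we check that his argument applies to $\Mp_{2n}$.
Let $t_g$ be the normalized function attached to the double coset of $g$.
Lift the elements $\varpi^{\omega_j}$, where the $\omega_j$ are the generators of the monoid of dominant cocharacters, continuously in $i$.
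For $\lambda = \sum_j a_j \omega_j$, the functions
\begin{equation}
\label{eq:gen}
 t_{k \varpi^\lambda k'} = t_k * \prod_j t_{\varpi^{\omega_j}}^{a_j} * t_{k'} \qquad (k, k' \in \Sp_{2n}(\cO/\varpi^m))
\end{equation}
span $H_m$.
The stabilizer $\Gamma_\lambda \subset \Sp_{2n}(\cO/\varpi^m)^2$ of the double coset of $\varpi^\lambda$ in $\Sp_{2n}$ does not depend on $i \ge m$.
It is an extension of a Levi subgroup of $\Sp_{2n}(\mathbb{F}_q)$ by a $p$-group, and acts on $t_{\varpi^\lambda}$ by a quadratic character.
This character is trivial on the diagonal torus, whose cover is abelian, and hence is trivial.
So \eqref{eq:gen} defines a linear bijection $H_m(F) \to H_m(F_i)$.
Convolution is locally constant in the family, so the finitely many defining relations of $H_m(F)$ hold in $H_m(F_i)$ for large $i$.
The resulting homomorphism agrees with the linear bijection by \eqref{eq:gen}.

The $K_m$-biinvariant matrix coefficients of $\pi$ and $\pi_i$ have the same values on corresponding double cosets, and these have the same volume.
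This gives the assertions on growth.
If $Q$ is a standard parabolic subgroup with Levi component $M$, then $\Ind_Q^G(\sigma)^{K_m}$ is a sum of copies of $\sigma^{K_m \cap M}$ indexed by $Q \backslash G / K_m$.
An element $f \in H_m$ acts on it by a matrix over the Hecke algebra of $M$ which does not depend on $\sigma$.
The entries are integrals of translates of $f$ over the unipotent radical, so they are locally constant in the family.
Applying this to finitely many generators, we get the compatibility with induction, for all $\sigma$ at once.

Finally, for generic $s$, an intertwining operator $\Ind(|\cdot|^s \otimes \pi) \to \Ind(|\cdot|^{-s} \otimes \pi)$ is unique up to a scalar.
The standard one is fixed by its value at $1$ on a section supported in the open cell.
This is an integral over a compact set, and is the same for all large $i$.
\end{proof}

For $\GL_k$ and large $i$, the bijection on representations of level $m$ corresponds to Deligne's transfer $\phi \mapsto \phi_i$ of parameters \cite{abps,ganapathy}.
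(Until the end of \S\ref{s:local}, the subscript $i$ always refers to the field.)
This transfer preserves direct sums, symplecticity, conductors and root numbers, and for large $i$ it reaches all parameters of a given dimension and bounded conductor \cite{deligne}.
The Whittaker models are identified through a bijection of double cosets \cite{lemaire,ganapathy} which commutes with $\theta$.
Hence the normalized actions of $\theta$ on $\tau_\phi$ and $\tau_{\phi_i}$ correspond.

\subsection{A key estimate}

We show that no mass escapes to the singular set as $i \to \infty$.
Let $X$ be of type A or C.
Fix $l \ge 0$, and let $C_i \subset X(F_i)$ be the set of elements $g\theta$ or $g$ such that the entries of $g$ and $g^{-1}$ have absolute value at most $q^l$.
We give $K = G(\cO)$ and its cosets in $X$ volume one, and write $\delta(\gamma) = |\disc P_\gamma|$.

\begin{lem}
\label{l:tight}
As $t \to 0$, the quantity
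\[
 V_i(t) = \vol \{ (\gamma, g) \in C_i \times G(F_i) \mid \text{$\gamma$ is elliptic, $\delta(\gamma) < t$, $g^{-1} \gamma g \in C_i$} \}
\]
tends to $0$ uniformly in $i$.
\end{lem}

\begin{proof}
All constants below are independent of $i$.

We first claim that if $\gamma \in C_i$ is elliptic and $g^{-1}\gamma g \in C_i$, then the entries of $g^{\pm 1}$ are $O(\delta(\gamma)^{-4})$.
Say that two lattices are within $\rho$ of each other if each is carried into the other by a scalar of absolute value $\gg \rho^{-1}$.
Put $\delta = \delta(\gamma)$, $L = \cO^{2n}$ and $L' = gL$, and let $\cO_E$ be the maximal order of $E = F_i[y]$.
Since $\gamma$ is elliptic, $y \in \cO_E$.
By assumption, each of $L$ and $L'$ is within $1$ of its dual for $\beta$ and of its $\cO[y]$-span.
The discriminant carries $\cO_E$ into $\cO[y]$.
Hence $\cO_E L$ and $\cO_E L'$ are within $\delta^{-1}$ of $L$ and $L'$, respectively, and so within $\delta^{-2}$ of their own duals.
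Write $\cO_E L' = z \cO_E L$ with $z \in E^\times$.
The dual of this lattice is $\bar{z}^{-1}$ times the dual of $\cO_E L$, so $(z\bar{z})^{\pm 1}$ has absolute value $O(\delta^{-4})$ in each factor of $E$.
By ellipticity, $z$ and $\bar{z}$ have the same absolute value in each factor.
Thus $L'$ is within $\delta^{-4}$ of $L$, as claimed.

Next, let $B$ be the standard Borel subgroup of $G$.
We claim that there is $e > 0$ such that
\begin{equation}
\label{eq:sublevel}
 \vol \{ b \in B(\cO) \mid \delta(\gamma b) < t \} \ll t^e \qquad (\gamma \in C_i, \ t > 0).
\end{equation}
Work over an algebraic closure, and let $\gamma_0$ be a regular diagonal element of $X$.
If $U^-$ is the opposite unipotent subgroup, then all elements of $U^- \gamma_0$ have the same polynomial as $\gamma_0$.
As $U^-$ meets every Bruhat cell, $B \gamma B$ contains a regular element, and by conjugation so does $\gamma B$.
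Hence $b \mapsto \disc P_{\gamma b}$ is a nonzero Laurent polynomial.
Its degree is bounded and its coefficients are continuous on the compact family $(C_i)$, so its largest coefficient is bounded below.
The elementary bound for the measure of the set where a polynomial is small now gives \eqref{eq:sublevel}.

We apply the Cartan decomposition to $g$, letting $\lambda$ run over the chamber for which $K_\lambda = K \cap \varpi^\lambda K \varpi^{-\lambda}$ contains $B(\cO)$.
This gives
\[
 V_i(t) = \sum_\lambda [K : K_\lambda] \vol \{ \gamma \in C_i \cap \varpi^\lambda C_i \varpi^{-\lambda} \mid \text{$\gamma$ is elliptic, $\delta(\gamma) < t$} \}.
\]
The set $C_i$ is a union of boundedly many cosets of $K$.
So $C_i \cap \varpi^\lambda C_i \varpi^{-\lambda}$ is a union of boundedly many cosets of $K_\lambda$, each of volume $[K:K_\lambda]^{-1}$.
By the first claim, its elliptic elements satisfy $\delta(\gamma) \ll q^{-|\lambda|/4}$, where $|\lambda| = \max_j |\lambda_j|$.
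Averaging over $B(\cO)$ and using \eqref{eq:sublevel}, we obtain
\[
 V_i(t) \ll \sum_\lambda \min(t, q^{-|\lambda|/4})^e,
\]
which tends to $0$.
\end{proof}

\begin{cor}
\label{c:tight}
Let $\Theta$ be a virtual character of $\Mp_{2n}(F)$, or a twisted character of $\GL_{2n}(F)$, of level $m$, and let $f$ be a $K_m$-biinvariant test function.
Assume that, for large finite $i$, the norms $\|\Theta_i\|$ are bounded and the nonelliptic elements contribute zero to $\int f_i \Theta_i$.
If $\Theta$ vanishes on the elliptic set, then $\Theta(f) = 0$.
\end{cor}

\begin{proof}
For large $i$, $\Theta(f) = \Theta_i(f_i)$ is the integral of $f_i \Theta_i$ over the elliptic set.
Fix $t > 0$.
The restriction of $(f_i)$ to the elliptic elements with $\delta(\gamma) \ge t$ is locally constant on the family by Lemma \ref{l:const}.
By Lemma \ref{l:kaz}, applied at a higher level, it contributes zero for large $i$.
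Let $f_i'$ be the restriction of $f_i$ to the other elliptic elements.
By the Weyl integration formula, the square of the $L^2$-norm of its normalized orbital integrals is
\[
 \ll \int_{X(F_i)} \int_{G(F_i)} |f_i'(\gamma) f_i'(g^{-1}\gamma g)| \, dg \, d\gamma \ll V_i(t)
\]
for a suitable $l$.
The Cauchy--Schwarz inequality gives $|\Theta(f)| \ll \sup_i V_i(t)^{1/2}$, and we let $t \to 0$.
\end{proof}

\section{\textbf{Local $L$-packets}}
\label{s:local}

\subsection{Linear independence on the regular set}

\begin{prop}
\label{p:indep}
The irreducible characters of $\Mp_{2n}(F)$ are linearly independent on the space of regular test functions.
\end{prop}

\begin{proof}
We first show that a virtual character $\Theta$ which vanishes on the elliptic set is a combination of properly induced ones.
By the Langlands classification, we may assume that $\Theta$ is a combination of tempered characters, say of level $m$.
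By Lemma \ref{l:kaz}, the cuspidal functions in $H_m$ are the same for all large $i$.
By \S\ref{ss:char0}(d) and Corollary \ref{c:tight}, $\Theta$ kills all of them.
Hence $\Theta_i$ kills all cuspidal functions and is a combination of properly induced characters, which we may take of level $m$.
The same then holds for $\Theta$.

The corresponding statement for $\GL_k(F)$ follows from Badulescu's orthogonality relations \cite{badulescu}.
Taking tensor products, we get it for every Levi subgroup $M$.

Now let $\Theta$ vanish on the regular set, and let $R^j$ be the span of the characters induced from Levi subgroups of corank at least $j$.
Suppose that $\Theta \in R^j$.
Write $\Theta \equiv \sum_M \Ind \Theta_M$ modulo $R^{j+1}$, where $M$ runs over the classes of corank $j$ and $\Theta_M$ is invariant under the Weyl group of $M$.
By the formula for induced characters, $\Theta_M$ vanishes at the elliptic elements of $M$ which are regular in $\Sp_{2n}$.
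A compact set of elliptic elements of $M$ becomes regular in $\Sp_{2n}$ after translation by any sufficiently dominant element of the center of $M$, and $\Theta_M$ is finite under this center.
So $\Theta_M$ vanishes on the whole elliptic set of $M$, and $\Theta \in R^{j+1}$.
By induction, $\Theta = 0$.
\end{proof}

\subsection{Character relations}
\label{ss:relations}

Let $\phi$ be tempered symplectic and $g \in C_c^\infty(\cP_n(F))$.
Choose a regular $f$ of type A with $f^{n,0} = g$.
By Lemmas \ref{l:const} and \ref{l:kaz} and \S\ref{ss:char0}(a), we have $\tr \tau_\phi(f) = \ST_{\phi_i}(g_i)$ for large $i$.
So we may define $\ST_\phi$ by
\begin{equation}
\label{eq:ST}
 \ST_\phi(f^{n,0}) = \tr \tau_\phi(f),
\end{equation}
and then $\ST_\phi(g) = \ST_{\phi_i}(g_i)$ for large $i$.
Let $\pi_{i,\eta}$, for $\eta \in \hat{S}_\phi = \hat{S}_{\phi_i}$, be the members of the packet of $\phi_i$.
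By \S\ref{ss:char0}(b), for each regular $f$ on $\Mp_{2n}(F)$ we have
\begin{equation}
\label{eq:ecr-i}
 \sum_\eta \eta(\phi'') \tr \pi_{i,\eta}(f_i) = \epsilon(\phi'') \, (\ST_{\phi'} \otimes \ST_{\phi''})(f^{n',n''}) \qquad \text{for large $i$.}
\end{equation}
To pass to the limit, we have to bound the level of $\pi_{i,\eta}$.

\begin{lem}
\label{l:level}
For each $a$, there exists $m$ such that, for all large finite $i$, every irreducible representation of $\Mp_{2n}(F_i)$ whose parameter has conductor at most $a$ is of level $m$.
\end{lem}

\begin{proof}
For general linear groups, the conductor bounds the level.
Moreover, there are only finitely many discrete parameters over $F$ of bounded dimension and conductor.
By \S\ref{ss:char0}(b), it therefore suffices to bound the level of $\pi_{i,\eta}$ for one discrete $\phi$.

We claim that $\ST_\phi$ does not vanish on the elliptic set.
Let $\tau_\phi$ be of level $m_0$.
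For one large $i$, take a $K_{m_0}$-biinvariant function of type A which has trace $1$ on $\tau_{\phi_i}$ and trace $0$ for all nondiscrete tempered symplectic parameters.
Let $\tilde{f}$ be the corresponding function over $F$.
By \S\ref{ss:kazhdan}, $\tilde{f}_i$ has the same properties for all large $i$, so $\tilde{f}_i^{n,0}$ vanishes at nonelliptic $P$.
By \S\ref{ss:char0}(a) and (d), the elliptic norms of the twisted characters of the $\tau_{\phi_i}$ are bounded in terms of $n$.
Since $\tr \tau_\phi(\tilde{f}) = 1$, the claim follows from Corollary \ref{c:tight}.

Choose $g$ with $\ST_\phi(g) \ne 0$, supported in a small neighborhood of an elliptic $P$.
The factorizations of $P$ give distinct characters $\kappa$.
By ($\Delta$1), there is a regular $f$ on $\Mp_{2n}(F)$ with $f^{n,0} = g$ and $f^{n',n''} = 0$ for $n'' > 0$.
Fourier inversion in \eqref{eq:ecr-i} gives $\tr \pi_{i,\eta}(f_i) = |S_\phi|^{-1} \ST_\phi(g) \ne 0$ for large $i$.
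So the level of $f$ bounds that of $\pi_{i,\eta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Write $\phi = \varphi \oplus \varphi^\vee \oplus \phi_0$ with $\phi_0$ discrete.
By Lemmas \ref{l:kaz} and \ref{l:level}, for large $i$ the representation $\pi_{i,\eta}$ corresponds to a constituent of $\Ind(\tau_\varphi \otimes \pi_0)$, where $\pi_0$ is a square-integrable representation of bounded level over $F$.
There are only finitely many such constituents.
Hence there is a family $(\pi_\eta)$ which corresponds to $(\pi_{i,\eta})$ for infinitely many $i$.
Its members are irreducible, tempered and pairwise inequivalent, and \eqref{eq:ecr} follows from \eqref{eq:ecr-i}.
Uniqueness follows from Fourier inversion and Proposition \ref{p:indep}.
\end{proof}

The proof shows that if $\phi$ is unramified and $\psi$ has order zero, then the packet of $\phi$ consists of the full unramified principal series with parameter $\phi$.

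\subsection{Plancherel measures}

\begin{lem}
\label{l:mu}
For irreducible representations $\pi$ of $\Mp_{2n}(F)$, the limit $\mu_\infty(\pi) = \lim_{s \to +\infty} |\mu(s,\pi)|$ exists and is bounded below by a positive constant.
If $\mu_\infty(\pi)$ is bounded above, then so is the level of $\pi$.
\end{lem}

\begin{proof}
Take $i$ large, depending on $\pi$, and let $a$ be the conductor of the parameter of $\pi_i$.
By Lemma \ref{l:kaz} and \S\ref{ss:char0}(c), we have $\mu_\infty(\pi) = c \, q^{a+d}$.
Here $d \in [0,2n]$ is the degree of the $L$-factor of that parameter, and $c > 0$ depends only on $n$, $q$ and the order of $\psi$.
So a bound for $\mu_\infty(\pi)$ bounds $a$.
By Lemma \ref{l:level}, it bounds the level of $\pi_i$, which is that of $\pi$.
\end{proof}

\section{\textbf{A simple trace formula}}

From now on, $F$ is a global function field of odd characteristic.
Fix a finite set $S$ of places outside of which $\psi$ has order zero, and a place $u \notin S$.

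\subsection{Test functions}
\label{ss:test}

Let $\nu$ run over the sequences of integers $\nu_1 > \dots > \nu_n > 0$.
We say that $\nu$ is \emph{$R$-generic} if $|\sum_j e_j \nu_j| > R$ for all nonzero $e \in \{0, \pm 1\}^n$.
A statement holds for \emph{sufficiently generic} $\nu$ if it holds for all $R$-generic $\nu$, for some $R$.
Let $\1_\nu$ be the characteristic function of the set of $P \in \cP_n(F_u)$ whose roots have valuations $\pm \nu_1, \dots, \pm \nu_n$.
Such polynomials split over $F_u$.

Let $I$ be the standard Iwahori subgroup at $u$.
We take an $I$-biinvariant function $f_\nu$ supported on $I \varpi^{(\nu,0)} I \theta$ in type A and on $I \varpi^\nu I$ in types C and D.
In type D, it is zero unless $V$ is split at $u$.
Since such double cosets multiply like the dominant cocharacters themselves, we have $\1_\nu(P_\gamma) = 1$ on the support of $f_\nu$.
In particular, $f_\nu$ is regular.
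It has trace zero on ramified principal series, so by ($\Delta$3), $f_\nu^{n,0}$ is a multiple of $\1_\nu$.

In types A and D, this multiple is nonzero by positivity, and we normalize it to be $1$.
In type C, we normalize $f_\nu$ as in Casselman's theorem \cite{casselman}, so that
\begin{equation}
\label{eq:casselman}
 \tr \pi_u(f_\nu) = \sum_t t^\nu
\end{equation}
for $\pi_u$ of finite length.
Here $t \in (\C^\times)^n$ runs over the unramified exponents, relative to $\chi_\psi$, of the normalized Jacquet module of $\pi_u$ for the Borel subgroup.
Let $e(\pi_u)$ be the number of these exponents.
It is positive if $\pi_u$ is unramified, and equals $2^n n!$ for a full unramified principal series.
Applying \eqref{eq:casselman} to the principal series shows that $f_\nu^{n,0} = \1_\nu$ in this type as well.
By ($\Delta$3), in all types we have
\begin{equation}
\label{eq:fl-u}
 f_\nu^{n',n''} = \sum_{\nu = \nu' \sqcup \nu''} \1_{\nu'} \otimes \1_{\nu''},
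\end{equation}
where $\nu'$ and $\nu''$ are complementary subsequences of lengths $n'$ and $n''$.

Let $\T_n$ be the tensor product of copies of $\cH_n$ indexed by the places outside $S \cup \{u\}$.
For a regular test function $f_S = \bigotimes_{v \in S} f_v$ of type $X$ and $h \in \T_n$, put $f = f_S \otimes f_\nu \otimes h_X$.

\begin{lem}
\label{l:ell}
Fix $f_S$ and $h$.
For sufficiently generic $\nu$, every $\gamma \in X(F)$ which has an adelic conjugate in the support of $f$ is elliptic.
\end{lem}

\begin{proof}
The element $\gamma$ is regular because $f_\nu$ is.
Suppose that $P_\gamma$ has a monic irreducible factor $Q$ which is not self-reciprocal.
No two roots of $Q$ are inverse to each other, so the valuation of $Q(0)$ at $u$ is $\sum_j e_j \nu_j$ with $e \ne 0$.
Its valuations at the other places are bounded independently of $\nu$, and vanish outside a fixed finite set.
This contradicts the product formula.
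\end{proof}

For such $\nu$, only finitely many classes contribute and their centralizers are anisotropic.
Hence the integral
\[
 J_X(f_S)(h,\nu) = \int_{G(F) \backslash G(\A)} \sum_{\gamma \in X(F)} f(g^{-1} \gamma g) \, dg
\]
converges absolutely.
In type D it includes a sum over $V$, with finitely many nonzero terms.

\subsection{Stabilization}

Identify two functions of $\nu$ if they agree for sufficiently generic $\nu$, and let $\cM_n$ be the space of linear maps from $\T_n$ to the space of such germs.
This is a $\T_n$-module, and $J_X(f_S) \in \cM_n$.

A character $c$ of $\T_n$ will be called a \emph{system}; it is a family of semisimple classes in $\GL_{2n}(\C)$.
Since $\T_n$ has countable dimension, every maximal ideal is the kernel of a system.
The \emph{support} of $\Lambda \in \cM_n$ is the set of systems which vanish on its annihilator.
We write $\Lambda_1 \equiv_c \Lambda_2$ if $c \notin \supp(\Lambda_1 - \Lambda_2)$.
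For $\Lambda' \in \cM_{n'}$ and $\Lambda'' \in \cM_{n''}$, define $\Lambda' * \Lambda'' \in \cM_{n'+n''}$ by
\[
 (\Lambda' * \Lambda'')(h,\nu) = \sum_{\nu = \nu' \sqcup \nu''} \sum \Lambda'(h',\nu') \, \Lambda''(h'',\nu'').
\]
Since $\T_{n'} \otimes \T_{n''}$ is integral over $\T_{n'+n''}$, the lying-over theorem gives
\begin{equation}
\label{eq:supp}
 \supp(\Lambda' * \Lambda'') \subset \{ c' \oplus c'' \mid c' \in \supp \Lambda', \ c'' \in \supp \Lambda'' \}.
\end{equation}

For an elliptic $P \in \cP_n(F)$ with $k$ irreducible factors, put $a(P) = 2^{-k} \vol(T_P(F) \backslash T_P(\A))$.
For $g \in C_c^\infty(\cP_n(F_S))$, define $\cB_n(g) \in \cM_n$ by the finite sum
\[
 \cB_n(g)(h,\nu) = \sum_{P \text{ elliptic}} a(P) \, g(P) \, \1_\nu(P) \prod_{v \notin S \cup \{u\}} b(h_v)(P),
\]
where $h = \bigotimes_v h_v$.
Define $\cD_n(g)$ in the same way with $d$ in place of $b$.
For $n=0$, both are $1$.
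We extend products such as $\cB_{n'}(g') * \cD_{n''}(g'')$ bilinearly to functions on $\cP_{n'}(F_S) \times \cP_{n''}(F_S)$.

\begin{prop}
\label{p:stab}
With sums over $n' + n'' = n$, we have
\begin{gather*}
 J_A(f_S) = \sum (\cB_{n'} * \cD_{n''})(f_S^{n',n''}), \qquad
 J_C(f_S) = \sum (\cB_{n'} * \cB_{n''})(f_S^{n',n''}), \\
 J_D(f_S) = \sum (\cD_{n'} * \cD_{n''})(f_S^{n',n''}).
\end{gather*}
\end{prop}

\begin{proof}
This is the usual stabilization of regular elliptic terms (compare \cite{li3}), which is elementary here.
By Lemma \ref{l:ell}, $J_X(f_S)(h,\nu)$ is the sum over the elliptic classes $\gamma$ of $\vol(T_{P_\gamma}(F) \backslash T_{P_\gamma}(\A))$ times the adelic orbital integral of $f$.

Fix an elliptic $P$ with $k$ irreducible factors, and a rational class with polynomial $P$.
The adelic classes with polynomial $P$ are then indexed by $\bigoplus_v H^1(F_v,T_P)$, and finitely many of them meet the support of $f$.
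By the Hasse norm theorem and reciprocity, the rational classes are indexed by the common kernel of the $2^k$ characters $\kappa$ attached to the global factorizations $(P',P'')$.
By ($\Delta$1) and ($\Delta$2), the function
\[
 2^{-k} \sum_{(P',P'')} \prod_v \Delta(\gamma_v; P', P'')
\]
therefore equals $1$ at rational classes (with their rational lifts in type C) and vanishes at all other classes.
Since $\prod_v |D(\gamma)|_v = 1$, the contribution of $P$ is
\[
 a(P) \sum_{(P',P'')} \prod_v f_v^{n',n''}(P',P'').
\]
We have $a(P) = a(P')a(P'')$.
Now insert \eqref{eq:fl-u} and Corollary \ref{c:fl}.
Every pair of elliptic polynomials at which $\1_{\nu'} \otimes \1_{\nu''}$ is nonzero is a factorization of some elliptic $P$, so we get the stated formulas.
\end{proof}

\subsection{The spectral side}
\label{ss:spectral}

Let $G$ be $\GL_{2n}$, $\SO(V)$ or $\Mp_{2n}$.
Let $K$ be a compact open subgroup of $G(\A)$ which is hyperspecial outside $S \cup \{u\}$, and let $\mathcal{C}$ be the space of compactly supported functions on $G(F) \backslash G(\A) / K$, genuine in the last case.
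We recall some facts from \cite[Chapters I and II]{mw}, which cover function fields and metaplectic groups.
The space $\mathcal{C}$ is a finite orthogonal sum of spaces of pseudo-Eisenstein series, indexed by the inertial classes of cuspidal data of level $K$.
Each class is a torsor $\cT$ under a complex torus, and $\T_n$ acts on the corresponding summand through regular functions on $\cT$.

The ring of regular functions on $\cT$ is integral over the image of $\T_n$, as one sees from the Satake isomorphism at a single place.
Hence the following holds.
\begin{enumerate}[label=(M)]
\item Given closed subsets of finitely many classes $\cT$, none of whose points has system $c$, there exists $h_0 \in \T_n$ which vanishes on these subsets and satisfies $h_0(c) \ne 0$.
\end{enumerate}

We call a system \emph{automorphic} if it comes from an isobaric representation of $\GL_{2n}(\A)$ which is unramified outside $S \cup \{u\}$, and \emph{orthogonal} if moreover the associated $\ell$-adic representation is orthogonal.
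We call it \emph{Eisenstein} if it comes from a cuspidal datum on a proper Levi subgroup of $\Mp_{2n}$.
If $\phi$ is unramified outside $S \cup \{u\}$, we also write $\phi$ for its system.

\begin{prop}
\label{p:spec}
\begin{enumerate}
\item The support of $J_A(f_S)$ consists of automorphic systems, and that of $J_D(f_S)$ of orthogonal systems.
\item If $\phi = \phi_1 \oplus \dots \oplus \phi_r$ is a generic elliptic $A$-parameter which is unramified outside $S \cup \{u\}$, then
\[
 J_A(f_S)(h,\nu) \equiv_\phi 2^{-r} \, h(\phi) \, \ST_{\phi_S}(f_S^{n,0}) \, \ST_{\phi_u}(\1_\nu).
\]
\item If $c$ is not Eisenstein, then every irreducible summand $\pi$ of $L^2_{\disc}(\Mp_{2n})$ with system $c$ is cuspidal, and
\[
 J_C(f_S)(h,\nu) \equiv_c h(c) \sum_\pi m(\pi) \tr \pi_S(f_S) \tr \pi_u(f_\nu),
\]
where the sum is over these $\pi$ and $m(\pi)$ is the multiplicity.
\end{enumerate}
\end{prop}

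\begin{proof}
Choose $K$ with $K_u = I$ such that $f_S$ is biinvariant; it does not depend on $h$ or $\nu$.

(1) If $h_0$ kills $\mathcal{C}$, then the kernel attached to $h_0 h$ is zero, so $h_0$ kills $J_X(f_S)$.
In type D we apply this to the finitely many $V$ that occur, and to the conjugates of $f$ by representatives of $\OO(V)/\SO(V)$ at the places in $S \cup \{u\}$.
The systems of cuspidal data for $\GL_{2n}$ are automorphic.
Those for $\SO(V)$ are orthogonal, by \cite{llaff} for the general linear factors of the Levi subgroup and by \cite[Th\'eor\`eme 0.1 and \S 12]{vlaff} for its orthogonal factor.
Now apply (M).

(2) This is Proposition \ref{p:eis} below, combined with \eqref{eq:ST}.

(3) By (M), some $h_0$ with $h_0(c) = 1$ kills all pseudo-Eisenstein series from proper Levi subgroups, and all cusp forms of level $K$ whose system is not $c$.
It is then the projection onto the finite-dimensional space of cusp forms of level $K$ with system $c$.
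Both assertions follow, since $K$ can be taken arbitrarily small at $S \cup \{u\}$ for the first one.
\end{proof}

\section{\textbf{Proof of the multiplicity formula}}

\subsection{The stable sums}

\begin{prop}
\label{p:stable}
The support of $\cD_n(g)$ consists of orthogonal systems, and that of $\cB_n(g)$ of automorphic systems.
If $\phi$ is as in Proposition \ref{p:spec}\textup{(2)}, then
\begin{equation}
\label{eq:B}
 \cB_n(g)(h,\nu) \equiv_\phi 2^{-r} \, h(\phi) \, \ST_{\phi_S}(g) \, \ST_{\phi_u}(\1_\nu).
\end{equation}
\end{prop}

\begin{proof}
We argue by induction on $n$, and may assume that $g = \bigotimes_v g_v$.
In type D, every local polynomial $P$ has a class $\gamma$ with $\Delta(\gamma; 1, P) = 1$, and $\Delta(\gamma; P, 1) = 1$ always.
So we can choose a regular $f_S$ with $f_S^{n,0} = f_S^{0,n} = g$.
By Proposition \ref{p:stab}, $2\cD_n(g)$ is $J_D(f_S)$ minus terms $\cD_{n'} * \cD_{n''}$ with $n', n'' < n$.
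The first assertion follows from Proposition \ref{p:spec}(1) and \eqref{eq:supp}.

Next choose $f_S$ of type A with $f_S^{n,0} = g$.
Then $\cB_n(g)$ is $J_A(f_S)$ minus terms $\cB_{n'} * \cD_{n''}$ with $n'' > 0$, which gives the second assertion in the same way.
If $\phi$ were in the support of one of these terms, then by strong multiplicity one, a nonempty subsum of $\phi$ would be orthogonal.
This is impossible, since its summands are symplectic and pairwise distinct.
Thus $\cB_n(g) \equiv_\phi J_A(f_S)$, and \eqref{eq:B} follows from Proposition \ref{p:spec}(2).
\end{proof}

\subsection{Separation of representations}

\begin{lem}
\label{l:finite}
Only finitely many cuspidal representations of $\Mp_{2n}(\A)$ are unramified outside $S \cup \{u\}$ and have a given system.
\end{lem}

\begin{proof}
Let $\pi$ be one of them.
The global intertwining operators on $\Ind(|\cdot|^s \otimes \pi)$ satisfy $M(-s)M(s) = 1$ \cite[IV.1.10]{mw}.
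On vectors which are unramified outside $S \cup \{u\}$, the operator $M(s)$ is the product of the local operators at $S \cup \{u\}$ and a meromorphic function which depends only on the system.
Hence $\prod_{v \in S \cup \{u\}} \mu_\infty(\pi_v)$ depends only on the system.
By Lemma \ref{l:mu}, the level of $\pi$ is bounded, and the space of cusp forms of a given level is finite-dimensional.
\end{proof}

\begin{lem}
\label{l:sep}
Suppose that a finite sum $\sum_\pi a_\pi \tr \pi_S(f_S) \tr \pi_u(f_\nu)$ vanishes for every regular $f_S$ and sufficiently generic $\nu$.
Then $\sum_\pi a_\pi e(\pi_u) \pi_S = 0$ as a virtual representation.
\end{lem}

\begin{proof}
By \eqref{eq:casselman}, the sum is a linear combination of characters $\nu \mapsto t^\nu$ of $\Z^n$.
The $R$-generic $\nu$ contain arbitrarily large cubes, so this combination vanishes identically.
Evaluate it at $\nu = 0$ and apply Proposition \ref{p:indep} at each $v \in S$.
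\end{proof}

The first part of the next lemma is also a consequence of \cite{vlaff,zhao}.
We include a proof in our normalization.

\begin{lem}
\label{l:weak}
Every cuspidal representation $\pi$ of $\Mp_{2n}(\A)$ has the same Satake parameters as some isobaric representation of $\GL_{2n}(\A)$ at almost all places.
The system of a generic elliptic $A$-parameter is not Eisenstein.
\end{lem}

\begin{proof}
By induction on $n$, an Eisenstein system agrees at almost all places with an isobaric sum $\tau \boxplus \tau^\vee \boxplus \tau_0$ with $\tau \ne 0$.
A multiplicity-free sum of self-dual cuspidal representations is not of this form, as in \cite[Proposition 4.1]{gi}.
This gives the second assertion.

Suppose that the first assertion fails for $\pi$, and choose $S$ so that $\pi$ is unramified outside $S$.
Then its system $c$ is neither Eisenstein nor automorphic.
By Propositions \ref{p:stab} and \ref{p:stable} and \eqref{eq:supp}, we have $J_C(f_S) \equiv_c 0$ for all regular $f_S$.
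By Proposition \ref{p:spec}(3) and Lemmas \ref{l:finite} and \ref{l:sep}, we get $\sum_{\pi'} m(\pi') e(\pi'_u) \pi'_S = 0$, where $\pi'$ runs over the cuspidal representations with system $c$.
This is absurd, because $e(\pi_u) > 0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

Let $\phi = \phi_1 \oplus \dots \oplus \phi_r$.
By Lemma \ref{l:weak} and Proposition \ref{p:spec}(3), the space $L^2_{\phi,\psi}(\Mp_{2n})$ is cuspidal.

Take any $S$ outside of which $\phi$ is unramified and $\psi$ has order zero, and any $u \notin S$.
By Proposition \ref{p:stable}, $\cB_k(g)$ is the sum of the right-hand sides of \eqref{eq:B} over the $2k$-dimensional subsums of $\phi$, plus a remainder whose support consists of automorphic systems which are not subsums of $\phi$.
By \eqref{eq:supp} and strong multiplicity one, the remainders do not contribute at $\phi$ to $\cB_{n'} * \cB_{n''}$.
Put $f_u = f_\nu$.
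Proposition \ref{p:stab} and \eqref{eq:fl-u} now give
\[
 J_C(f_S)(h,\nu) \equiv_\phi 2^{-r} h(\phi) \sum_{\phi = \phi' \oplus \phi''} \ \prod_{v \in S \cup \{u\}} (\ST_{\phi'_v} \otimes \ST_{\phi''_v})(f_v^{n',n''}),
\]
where $\phi''$ runs over the $2^r$ subsums of $\phi$.

For $v \notin S$, the group $S_{\phi_v}$ is trivial and $\epsilon(\phi''_v) = 1$.
Let $\pi_u^0$ be the principal series which is the only member of the packet of $\phi_u$.
By Theorem \ref{t:local}, the right-hand side equals
\[
 h(\phi) \tr \pi_u^0(f_\nu) \sum_{\eta \in \hat{S}_{\phi,\A}} \Big( 2^{-r} \sum_{\phi''} \epsilon(\tfrac12, \phi'') \prod_v \eta_v(\phi''_v) \Big) \tr \pi_{\eta,S}(f_S),
\]
and the expression in parentheses is $m_\eta$.
We compare this with Proposition \ref{p:spec}(3).
By Lemmas \ref{l:finite} and \ref{l:sep}, we obtain
\begin{equation}
\label{eq:final}
 \sum_\pi m(\pi) \, e(\pi_u) \, \pi_S = 2^n n! \sum_\eta m_\eta \, \pi_{\eta,S},
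\end{equation}
where $\pi$ runs over the irreducible summands of $L^2_{\disc}(\Mp_{2n})$ which are unramified with parameter $\phi_v$ at every $v \notin S \cup \{u\}$.

Let $\pi$ be an irreducible summand of $L^2_{\phi,\psi}(\Mp_{2n})$.
Choose $S$ so large that $\pi_v$ is unramified with parameter $\phi_v$ for all $v \notin S$.
Then $\pi_u = \pi_u^0$ and $e(\pi_u) = 2^n n!$.
The representations $\pi_{\eta,S}$ are irreducible and pairwise inequivalent.
So \eqref{eq:final} shows that $m(\pi) = 1$, and that $\pi \cong \pi_\eta$ for some $\eta$ with $m_\eta = 1$.

Conversely, let $m_\eta = 1$.
By \eqref{eq:final}, some summand $\pi$ of $L^2_{\phi,\psi}(\Mp_{2n})$ satisfies $\pi_S \cong \pi_{\eta,S}$.
By the previous paragraph, $\pi \cong \pi_{\eta'}$ for some $\eta'$.
The packets outside $S$ are singletons, so $\eta' = \eta$.
This proves Theorem \ref{t:main}. \qed

\appendix

\section{\textbf{The twisted trace of an Eisenstein series}}
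\label{a:eis}

Let $G = \GL_N$ with $N = 2n$.
Let $K \subset \prod_v G(\cO_v)$ be a $\theta$-stable open subgroup which is maximal outside $S \cup \{u\}$, and put $Y = G(F) \backslash G(\A)/K$.
Let $\phi_1, \dots, \phi_r$ be distinct self-dual cuspidal representations of $\GL_{N_1}(\A), \dots, \GL_{N_r}(\A)$, unramified outside $S \cup \{u\}$, with $\sum_j N_j = N$.
Let $\tau_\phi$ be the representation of $G(\A)$ induced from $\sigma = \bigotimes_j \phi_j$, with the Whittaker-normalized action of $\theta$.

\begin{prop}
\label{p:eis}
There exists $h_0 \in \T_n$ with $h_0(\phi) \ne 0$ and the following property.
If $f$ is a $K$-biinvariant test function on $G(\A)\theta$ and the kernel of $h_0 * f$ is integrable over the diagonal, then its integral is $2^{-r} h_0(\phi) \tr \tau_\phi(f)$.
\end{prop}

This is the term expected from the discrete part of the twisted trace formula (see \cite{ll}).
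We prove it directly, using a smooth version of the truncation by polygons in \cite{llaff}.

\subsection{A formula for the kernel}

We use the theory of Eisenstein series from \cite[II.1, IV.1]{mw}.
Let $Q = MU$ be the standard parabolic subgroup of type $(N_1, \dots, N_r)$.
Let $\cT$ be the set of unramified twists of $\sigma$ up to isomorphism.
It is a torus of dimension $r$ with origin $\sigma$, on which $\tau^\vee = \tau^{-1}$.
Let $\cT^1$ be its unitary part, with the probability measure.
The characters of $\cT$ are the $e^\lambda$, with $\lambda$ in a sublattice $\Lambda \subset \Z^r$ of finite index.
Let $W$ be the group of permutations of the blocks which preserve $\cT$.
It acts freely on $W\sigma$, and by strong multiplicity one, $W\sigma$ is the set of points of $\cT$ with system $\phi$.

Let $\cV$ be the space of compactly supported cuspidal functions on $U(\A) M(F) \backslash G(\A)/K$ in the inertial class of $\sigma$.
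By Mellin transform, it is the space of regular sections $\tau \mapsto \xi(\tau) \in \Ind(\tau)^K$ over $\cT$.
It is graded by the degrees $y \in \Z^r$ of the blocks.
It has a homogeneous orthonormal basis $\{ e^\lambda \xi_k \}$, with $\lambda \in \Lambda$ and $k$ in a finite set, and then $\{\xi_k(\tau)\}$ is an orthonormal basis of $\Ind(\tau)^K$ for $\tau \in \cT^1$.
For any permutation $w$ of the blocks, let $\cV_w$ be the analogous space for $w\sigma$.
Let $E : \cV_w \to C_c(Y)$ be the pseudo-Eisenstein series.

Eisenstein series and intertwining operators are rational, and regular at unitary points.
By (M), we can choose $B \in \T_n$ with $B(\phi) \ne 0$ which kills all the other inertial classes and clears the denominators of all Eisenstein series and intertwining operators of level $K$ for the permutations of $\cT$.
We may take $B$ self-adjoint and $\theta$-invariant.
For $\xi \in B\cV_w$, all contours can be moved freely.
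So each $M(w')\xi$ is compactly supported, and $E M(w')\xi = E\xi$ by the functional equation.
The $\cV$-component of the constant term of $E\xi$ is a sum of $|W|$ such terms $M(w')\xi$.
Hence $EE^*B = |W| B$ on $C_c(Y)$, where $E^*$ is the adjoint of $E : \cV \to C_c(Y)$.
It follows that the kernel of $B^2 * f$ is
\begin{equation}
\label{eq:kernel}
 |W|^{-1} \sum_\xi (R(f) e_\xi)(x) \, \overline{e_\xi(x')}, \qquad e_\xi = E(B\xi),
\end{equation}
where $R$ is the right regular representation and $\xi$ runs over the basis $\{ e^\lambda \xi_k \}$.
For each $x'$ the sum is finite.

For $w \in W$, put $\delta_w(\tau) = \tau \cdot (w\tau^\vee)^{-1}$.
Thus $\delta_1(\tau) = \tau^2$, and if $w \ne 1$, then $\delta_w^{-1}(1)$ does not meet $W\sigma$.
By (M), there is a $\theta$-invariant $h_1$ with $h_1(\phi) \ne 0$ which vanishes on $\delta_w^{-1}(1) \smallsetminus W\sigma$ for all $w \in W$.
We take $h_0 = B^2 h_1^{r+1}$ and put $f' = h_1^{r+1} * f$.

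\subsection{A cutoff function}

Let $\alpha : \R \to [0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
For a polygon $\rho : \{0, \dots, N\} \to \R$ with $\rho(0) = 0$, put
\[
 z_k = \rho(k) - \tfrac{k}{N} \rho(N) - 10k(N-k), \qquad
 \chi(\rho) = \alpha(\rho(N)) \, \alpha(-\rho(N)) \prod_{k=1}^{N-1} \alpha(z_k).
\]
We call $2\rho(k) - \rho(k-1) - \rho(k+1) = 20 + 2z_k - z_{k-1} - z_{k+1}$ the \emph{gap} at $k$.
If $\chi(\rho) \ne 0$ and $z_k \ge 0$, this gap exceeds $16$.
Consequently, $\chi(\rho) = \chi(\rho')$ whenever $|\rho - \rho'| \le 1$ and the two polygons agree at $N$ and at every $k$ where one of them has a gap of at least $10$.

A point $x \in Y$ gives a vector bundle of rank $N$.
Let $\rho_x$ be its Harder--Narasimhan polygon, and put $\chi_T(x) = \chi(\rho_x/T)$.
The function $\chi_T$ has finite support and tends to $1$ as $T \to \infty$.
For a degree $y \in \R^r$ of blocks of sizes $N_j$, in any order, let $\rho_y$ be the polygon with successive slopes $y_j/N_j$.
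We say that $y$ is \emph{$t$-dominant} if $y_j/N_j \ge y_{j'}/N_{j'} - t$ whenever $j < j'$.

\begin{lem}
\label{l:cutoff}
There exists $\varepsilon > 0$ such that, for large $T$, we have $\chi_T \cdot E\xi = \chi(\rho_y/T) \, E\xi$ for all $w$ and all $\xi \in \cV_w$ which are homogeneous of a $2\varepsilon T$-dominant degree $y$.
\end{lem}

\begin{proof}
Cusp forms have compact support modulo the center.
So a bundle $x$ in the support of $E\xi$ has a filtration whose $j$-th quotient has degree $y_j$ and all slopes $y_j/N_j + O(1)$.
If $\rho^+$ is the Harder--Narasimhan polygon of the direct sum of these quotients, then $\rho_y \le \rho_x \le \rho^+$.
For small $\varepsilon$ and large $T$, we have $\rho^+ - \rho_y \le T$.
If $\rho_x$ or $\rho_y$ has a gap of at least $10T$ at $k$, then $\rho_y$ has a gap of at least $6T$ there.
In this case $k$ is the end of a block, and all slopes of the quotients before it exceed all slopes after it.
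Hence $\rho^+(k) = \rho_y(k) = \rho_x(k)$.
Therefore $\chi(\rho_x/T) = \chi(\rho_y/T)$.
\end{proof}

\subsection{Proof of Proposition \ref{p:eis}}

By \eqref{eq:kernel} and dominated convergence, the integral in question is
\begin{equation}
\label{eq:limit}
 \lim_{T \to \infty} |W|^{-1} \sum_\xi \langle R(f') e_\xi, \chi_T e_\xi \rangle.
\end{equation}
Choose a partition of unity $1 = \sum_w a_w$ on $\R^r$, indexed by all permutations, such that $a_w$ is smooth with bounded derivatives and $wy$ is $\varepsilon$-dominant on its support.
Let $\xi = e^\lambda \xi_k$ have degree $y$.
Then
\[
 M(w) B\xi = \sum_\mu e^{w\lambda} \xi_{k,w,\mu},
\]
where $\mu$ runs over a fixed finite set, $\xi_{k,w,\mu} \in \cV_w$ does not depend on $\lambda$, and the $\mu$-th term has degree $wy + \mu$.
Since $e_\xi = E M(w) B\xi$ for every $w$, Lemma \ref{l:cutoff} gives, for large $T$,
\[
 \chi_T e_\xi = \sum_{w,\mu} b_T(\lambda) \, E(e^{w\lambda} \xi_{k,w,\mu}), \qquad
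 b_T(\lambda) = a_w(y/T) \, \chi(\rho_{wy+\mu}/T).
\]
By the scalar product formula for pseudo-Eisenstein series, the sum in \eqref{eq:limit} is therefore a finite sum, over $k$, $w$, $\mu$ and $w' \in W$, of expressions
\begin{equation}
\label{eq:term}
 \sum_{\lambda \in \Lambda} b_T(\lambda) \int_{\cT^1} e^\lambda(\delta_{w'}(\tau)) \, h_1(\tau)^{r+1} \, \Psi(\tau) \, d\tau,
\end{equation}
where $\Psi$ is a regular function on $\cT$ which depends on neither $\lambda$ nor $T$.

Suppose that $w' \ne 1$.
The function $b_T$ is supported on $|\lambda| \ll T$ and its differences of order $j$ are $O(T^{-j})$.
Summing by parts $r+1$ times, we find
\[
 \sum_\lambda b_T(\lambda) e^\lambda(s) \ll T^{-1} \operatorname{dist}(s,1)^{-r-1} \qquad (s \in \cT^1).
\]
Since $h_1$ vanishes on $\delta_{w'}^{-1}(1)$, we have $|h_1(\tau)| \ll \operatorname{dist}(\delta_{w'}(\tau),1)$.
So \eqref{eq:term} is $O(T^{-1})$.

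Suppose that $w' = 1$.
Then $\delta_1(\tau) = \tau^2$, so the integral in \eqref{eq:term} vanishes for $\lambda$ outside a fixed finite set.
In the limit we may replace $b_T(\lambda)$ by $a_w(0)$.
Summing over $\mu$ and $w$, and using the unitarity and multiplicativity of the intertwining operators, we recover the term $w' = 1$ of the scalar product formula for $\langle R(f') e_\xi, e_\xi \rangle$.
For any regular function $\Phi$ on $\cT$, we have
\[
 \sum_\lambda \int_{\cT^1} e^\lambda(\tau^2) \, \Phi(\tau) \, d\tau = 2^{-r} \sum_{\tau^2 = 1} \Phi(\tau).
\]
Let $w_0$ reverse the order of the blocks.
Summing over $k$, we see that \eqref{eq:limit} equals
\[
 2^{-r} |W|^{-1} \sum_{\tau^2 = 1} h_0(\tau) \tr \big( M(w_0) R(f) \mid \Ind(\tau)^K \big).
\]
By the choice of $h_1$, only the $|W|$ points of $W\sigma$ contribute.
At such a point $\Ind(\tau) \cong \tau_\phi$, and the Eisenstein series intertwines $M(w_0) R(\theta)$ with the natural action of $\theta$ on automorphic forms.
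The latter preserves the global Whittaker coefficient.
This coefficient is nonzero on the Eisenstein series \cite{shahidi}, because $L(s, \phi_j \times \phi_{j'})$ has no pole at $s=1$ for $j \ne j'$.
Hence $M(w_0) R(\theta)$ is the Whittaker-normalized action, and each trace is $\tr \tau_\phi(f)$. \qed

\end{document}
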